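\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Wick#1{\mathord{{:}{#1}{:}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cyl}{\mathfrak{F}C_b^\infty}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Law}{\mathrm{Law}}

\title[Long-time behaviour of the dynamical $P(\Phi)_2$ model]{Convergence to equilibrium and sharp loss of ergodicity for the dynamical $P(\Phi)_2$ model on the plane}
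\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic quantization, singular SPDE, Gibbs measure, Kolmogorov operator, phase transition}
\subjclass[2020]{81S20, 60H15, 82C26, 82B26}

\begin{document}

\begin{abstract}
We study the stochastic quantization equation of the $P(\Phi)_2$ model on the plane, for an arbitrary interaction and an arbitrary initial condition. We prove that the law of the solution approaches the set of Gibbs measures as $t\to\infty$, also when several phases coexist. The error in the integration by parts formula at time $t$ is $O((\log t)^{-\gamma})$ for every $\gamma<1/2$, uniformly in the initial condition. For the $\Phi^4_2$ model we also prove that there are at least two invariant measures everywhere below the point at which the susceptibility diverges. Together with a theorem of Bauerschmidt, Dagallier and Weber, this shows that the transition to non-ergodicity is sharp. The main tool is an inequality, derived from the linearized equation, which bounds the error by the square root of an entropy times a martingale increment.
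\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $P$ be a real polynomial of even degree $n\ge4$ with positive leading coefficient. Put $A=1-\Delta$, and let $\mu_0$ be the centred Gaussian measure on $\mathcal S'(\R^2)$ with covariance $A^{-1}$. The $P(\Phi)_2$ fields are the Gibbs measures, in the sense of \cite{GRS75}, attached to the formal expression
\[
 \frac1{\mathcal Z}\exp\Big(-\int_{\R^2}\Wick{P(\phi)}\,dx\Big)\mu_0(d\phi).
\]
There may be more than one. Parisi and Wu \cite{PW81} proposed to obtain such measures as the large-time limit of the equation
\begin{equation}\label{eq:sq}
 \partial_t\Phi_t=-\frac12A\Phi_t-\frac12\Wick{P'(\Phi_t)}+\partial_tW_t ,
\end{equation}
where $W$ is a cylindrical Wiener process on $L^2(\R^2)$. The subject of this paper is whether their proposal is correct in infinite volume.

Let $\Cyl$ be the class of functions $G(\phi)=g(\langle\phi,l_1\rangle,\dots,\langle\phi,l_m\rangle)$ with $l_i\in C_c^\infty(\R^2)$ and $g\in C_b^\infty(\R^m)$. For $h\in C_c^\infty(\R^2)$ we set
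\begin{equation}\label{eq:defD}
 \cD_hG(\phi)\coloneqq DG(\phi)[h]-G(\phi)\big\langle A\phi+\Wick{P'(\phi)},h\big\rangle .
\end{equation}
The Gibbs property is expressed by the integration by parts formula
\begin{equation}\label{eq:ibp}
 \int\cD_hG\,d\nu=0,\qquad h\in C_c^\infty(\R^2),\quad G\in\Cyl .
\end{equation}
The Kolmogorov operator of \eqref{eq:sq} is $\mathcal LG=\frac12\sum_i\cD_{l_i}(\partial_ig)$. Thus \eqref{eq:ibp} makes $\mathcal L$ symmetric in $L^2(\nu)$, and this is the basis of the Dirichlet form construction of the dynamics in \cite{AR91}.

We first review what is known. Strong solutions were constructed on the torus in \cite{DPD03} and, for quartic $P$, on the plane in \cite{MW17}. They were identified with the Dirichlet form solutions in \cite{RZZ17}. Recently Nagoji \cite{Nag26} proved that, for the infinite-volume $\Phi^4_2$ measure, the restriction of $\mathcal L$ to $\Cyl$ determines the semigroup in every $L^p$ with $p<\infty$. In \cite{AKR97} the dynamics was shown to be ergodic in $L^2(\nu)$ when $\nu$ is a pure phase. In the Dirichlet form approach a Gibbs measure is given in advance. In infinite volume, however, the law of a solution is typically singular with respect to that measure, so this approach does not describe the fate of a general initial condition.

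Convergence from general initial conditions has been proved on the torus \cite{TW18}, and in infinite volume in regimes where the invariant measure is unique. Bauerschmidt, Dagallier and Weber \cite{BDW25} treated the $\Phi^4_2$ model whenever the susceptibility is finite. Duch, Hairer, Yi and Zhao \cite{DHYZ25} treated the $\Phi^4_3$ model at small coupling. The low-temperature regime is left open in both papers. In particular, \cite{BDW25} asks whether uniqueness fails as soon as the susceptibility threshold is crossed.

For lattice systems, Holley \cite{Hol71} proved that translation invariant laws approach the set of Gibbs measures. Without translation invariance, stationary measures are Gibbs in dimensions one and two \cite{HS77,Fri82}; see also \cite{BRW04}. Limit points are stationary in dimension one \cite{Mou95,RV96}, and reversible planar systems have no time-periodic laws \cite{JK}. Even on the lattice, these results do not identify the limit points of a general trajectory in the plane.

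Our argument rests on the following observation. Consider the dynamics on a torus of side $L$, started from a law with relative entropy $H$. We show that the error in \eqref{eq:ibp} at time $2T$ is at most a constant times
\begin{equation}\label{eq:heur}
 \frac{\sqrt H}{T}\,v ,
\end{equation}
where $v$ is the $L^2$-norm of the increment over $[0,T]$ of the martingale $\E[\langle\Phi_{2T},h\rangle\,|\,\cF_s]$. The proof uses reversibility and the fact that the linearized equation preserves positivity. In the plane $H$ is of order $L^2$, and the torus approximates the plane for times almost of order $L$. Hence $\sqrt H/T$ is almost bounded, but it is not small. The gain comes from $v$. Increments over disjoint dyadic time intervals are orthogonal, so one of the $\log t$ available scales has $v\lesssim(\log t)^{-1/2}$.

This leaves only a logarithmic margin, and we therefore need an almost linear bound on the speed of propagation. In \cite{KT25,DHYZ25,Nag26} the linearized equation is controlled with stopping times. We use Nelson's lower bound for Wick polynomials instead. It gives a pathwise growth rate which is only logarithmic in the size of the noise. Comparison with the torus through a propagation estimate and an entropy bound was used for the $\Phi^4_2$ model in \cite{BDW25}, there in combination with a log-Sobolev inequality.

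We now state the results. Solutions and Gibbs measures are defined in Section~\ref{sec:pre}. A solution is only required to exist for $t>0$, and nothing is assumed about its behaviour as $t\downarrow0$ or $|x|\to\infty$. We say that $\nu_j\to\nu$ \emph{locally} if $\int F\,d\nu_j\to\int F\,d\nu$ for every bounded measurable $F$ that depends only on the field in a bounded set.

\begin{thm}\label{thm:main}
Let $P$ be any polynomial as above.
\begin{enumerate}
\item For all $\gamma\in(0,1/2)$, $h\in C_c^\infty(\R^2)$ and $G\in\Cyl$ there is $C<\infty$ such that every solution of \eqref{eq:sq} on the plane satisfies
\[
 \big|\E[\cD_hG(\Phi_t)]\big|\le C(\log t)^{-\gamma},\qquad t\ge6 .
\]
\item Let $\Phi^j$ be solutions on the plane and let $t_j\to\infty$. Then the laws of $\Phi^j_{t_j}$ have a subsequence which converges locally, and every local limit point is a Gibbs measure.
\end{enumerate}
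\end{thm}

\begin{cor}\label{cor:main}
If $P$ has only one Gibbs measure, then the law of every solution converges locally to it, uniformly in the solution. For any $P$, if $t\mapsto\Law(\Phi_t)$ is periodic, then it is constant and equal to a Gibbs measure.
\end{cor}

The second theorem locates the point at which uniqueness is lost. Let $P(x)=\frac\lambda4x^4+\frac r2x^2$ with $\lambda>0$ fixed. Let $\mu_L$ be the corresponding measure on the torus of side $L$, and put
\[
 \chi_L(r)=L^{-2}\int\langle\phi,1\rangle^2\,d\mu_L,\qquad
 r_c=\inf\Big\{r\in\R\,;\ \sup_{L\ge1}\chi_L(r)<\infty\Big\}.
\]
For $r>r_c$ the invariant measure is unique and attracts all solutions exponentially fast \cite[Theorem~1.1]{BDW25}.

\begin{thm}\label{thm:sharp}
For every $\lambda>0$ and every $r<r_c$, the dynamical $\Phi^4_2$ model on the plane has two distinct invariant measures $\nu^+$ and $\nu^-$. They are translation invariant Gibbs measures, and
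\[
 \int\langle\phi,h\rangle\,d\nu^\pm=\pm m\int h\,dx,\qquad m\ge\frac23\sqrt{\frac{r_c-r}{\lambda}} .
\]
\end{thm}

\begin{rem}
Theorem~\ref{thm:sharp} is deduced from the differential inequality of Aizenman, Barsky and Fern\'andez \cite{ABF87}, who proved sharpness on the lattice. The point is that the $\Phi^4$ form of their inequality involves neither the lattice spacing nor the mass counterterm. The resulting bound on the magnetization, Proposition~\ref{prop:lattice}, therefore holds for the $\Phi^4_3$ measure as well.
\end{rem}

\begin{rem}
When there are several Gibbs measures, Theorem~\ref{thm:main} gives convergence to the set of Gibbs measures, not to a single one. We do not decide uniqueness at $r=r_c$, and we make no claim about the dynamics in three dimensions.
\end{rem}

Section~\ref{sec:pre} fixes the setting. In Section~\ref{sec:proof} we derive Theorem~\ref{thm:main} from three lemmas. The first is the bound \eqref{eq:heur}, proved in Section~\ref{sec:lin}. The second is the comparison with the torus, proved in Section~\ref{sec:per}. The third is a local entropy bound, proved in Appendix~\ref{app:stoch}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, and Appendix~\ref{app:apriori} contains the a priori estimates.

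\section{Preliminaries}\label{sec:pre}

\subsection{Local norms and Wick powers}
Fix $a=1/n$. For a distribution $X$ and $x\in\R^2$, put
\[
 \|X\|_x=\sup\ \ell^{a}\,\big|\langle X,\ell^{-2}\psi((\cdot-z)/\ell)\rangle\big| .
\]
The supremum is over $\ell\le1$, $B(z,\ell)\subset B(x,2)$ and $\psi\in C^1_c(B(0,1))$ with $\|\psi\|_{C^1}\le1$. This is the $\mathcal C^{-a}$-norm on $B(x,2)$. For a function $y$ we write $|y|_x=\|y\|_{C^{3/2}(B(x,2))}$. The symbol $\|\cdot\|$ without index denotes the spatial $L^2$-norm. We use the standard bounds
\begin{equation}\label{eq:norms}
\begin{gathered}
 \|yX\|_x\lesssim\|y\|_{C^1(B(x,2))}\|X\|_x,\qquad
 |\langle X,g\rangle|\lesssim\|g\|_{W^{1,1}}\sup_{x\in\operatorname{supp}g}\|X\|_x,\\
 \|X\|_{H^{-1/2}}^2\lesssim\sum_{z\in\Z^2}\|X\|_z^2 .
\end{gathered}
\end{equation}

Let $\phi_\delta=\varrho_\delta*\phi$, where $\varrho\in C_c^\infty$ is a fixed mollifier and $\delta\in\{2^{-j};j\ge0\}$. Put $c_\delta=\int\phi_\delta(0)^2d\mu_0$, so that $c_\delta\lesssim\log(2/\delta)$. For a polynomial $Q$ let $Q_\delta=e^{-c_\delta\partial^2/2}Q$. Let $\mathcal W$ be the set of $\phi$ such that
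\[
 \Wick{Q(\phi)}\coloneqq\lim_{\delta\to0}Q_\delta(\phi_\delta)
\]
exists in every norm $\|\cdot\|_x$ whenever $\deg Q\le n$. Then $\mu_0(\mathcal W)=1$. If $\phi\in\mathcal W$ and $y\in C^1$, then $\phi+y\in\mathcal W$ and
\begin{equation}\label{eq:shift}
 \Wick{Q(\phi+y)}=\sum_k\frac1{k!}Q^{(k)}(y)\,\Wick{\phi^k}.
\end{equation}
We write $\Wick{\phi_\delta^k}$ for $Q_\delta(\phi_\delta)$ when $Q(x)=x^k$. With a small $\kappa>0$ we set
\[
 [\phi]_x=\max_{k\le n}\Big(\|\Wick{\phi^k}\|_x+\sup_\delta\delta^{-\kappa}\|\Wick{\phi^k}-\Wick{\phi_\delta^k}\|_x\Big).
\]

A family of random variables $(\xi_i)$ is called \emph{moderate} if $\sup_i\|\xi_i\|_{L^p(\Omega)}\le Cp^M$ for some $C,M$ and all $p\ge2$. Sums and products of moderate families are moderate. Chebyshev's inequality with $p$ a multiple of $\log L$ gives $M'$ such that
\begin{equation}\label{eq:tail}
 \sup_i\mathbb P\big(|\xi_i|>(\log L)^{M'}\big)\le L^{-20}\qquad\text{for large }L .
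\end{equation}

\subsection{Solutions}
Let $W$ be a cylindrical Wiener process with respect to a filtration $(\cF_t)_{t\in\R}$, and let
\[
 Z_t=\int_{-\infty}^te^{-(t-s)A/2}\,dW_s ,
\]
so that $Z_t$ has law $\mu_0$. A \emph{solution} of \eqref{eq:sq} is an adapted process $\Phi=Z+Y$, $t>0$, such that $Y$ and $\nabla Y$ are continuous on $(0,\infty)\times\R^2$ and
\begin{equation}\label{eq:Y}
 \Big(\partial_t+\frac12A\Big)Y=-\frac12\Wick{P'(Z+Y)}
\end{equation}
in the sense of distributions. For quartic $P$, the solutions of \cite{MW17,BDW25} are of this form by the Schauder estimates. For general $P$, solutions are obtained from periodic ones by compactness, as in Section~\ref{sec:sharp}. A measure is \emph{invariant} if it is the law of $\Phi_t$ for all $t>0$, for some solution $\Phi$. Uniqueness of solutions on the plane is not used in the proofs.

Let $\Lambda_\rho=[-\rho,\rho]^2$ and $\T_L=\R^2/L\Z^2$, $L\ge1$. Distributions on $\T_L$ are regarded as periodic distributions on $\R^2$. Let $W^L$ be the periodic extension of the restriction of $W$ to $\Lambda_{L/2}$. Define $Z^L$, its law $\mu_{0,L}$, and solutions on $\T_L$ as above, with $W^L$ in place of $W$. We keep the constants $c_\delta$ of the plane, which only changes the lower order coefficients of $P$ relative to the periodic Wick ordering. Put
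\[
 V_L=\int_{\T_L}\Wick{P(\phi)}\,dx,\qquad \mu_L=\mathcal Z_L^{-1}e^{-V_L}\mu_{0,L}.
\]
We use the following known facts.

\begin{itemize}
\item[(F1)] For $\kappa$ small, the variables $\sup_{s\in[t,t+1]}[Z_s]_x$ and $\sup_{s\in[t,t+1]}[Z^L_s]_x$ form a moderate family indexed by $t,x,L$. This is the usual construction of Wick powers together with Gaussian hypercontractivity; see \cite[Section~5]{MW17}, \cite[Section~3]{RZZ17} and \cite{BDW25}.
\item[(F2)] We have $e^{-V_L}\in L^p(\mu_{0,L})$ for all $p<\infty$ \cite{Sim74}. For small $\alpha>0$, the equation on $\T_L$ has a unique global solution for every initial value in $\mathcal C^{-\alpha}(\T_L)$. The solution is a Markov process, and its semigroup $(\mathsf P_t)$ is symmetric in $L^2(\mu_L)$; see \cite{DPD03,TW18} and \cite[Section~3]{RZZ17}.
\end{itemize}

The next lemma is proved in Appendix~\ref{app:apriori}.

\begin{lem}\label{lem:apriori}
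\begin{enumerate}
\item The variables $\sup_{s\in[t,t+1]}|Y_s|_x$ form a moderate family, indexed by $t\ge5$, $x\in\R^2$, and all solutions on the plane or on any torus. The same holds for $\|\Wick{Q(\Phi_t)}\|_x$ if $\deg Q\le n$.
\item Let $\bar Z$ solve the equation with $P=0$ on $\T_L$ for $t\ge t_0$, and suppose that its Wick powers are bounded up to time $t_0$. Let $\Phi$ be the solution with the same noise and $\Phi_{t_0}=\bar Z_{t_0}$. Then, pathwise,
\[
 |\Phi_t-\bar Z_t|_x\le C\Big(1+\sup\big\{\|\Wick{\bar Z_s^k}\|_z\,;\ k\le n,\ |z-x|\le4,\ t_0\vee(t-4)\le s\le t\big\}\Big)^M .
\]
\end{enumerate}
The constants depend only on $n$, the leading coefficient of $P$, and a bound on the other coefficients.
\end{lem}

\subsection{Gibbs measures}
For an open disc $B$, let $\mathscr A(B)$ be the $\sigma$-field generated by $\langle\phi,l\rangle$, $l\in C_c^\infty(B)$, and let $V_B=\int_B\Wick{P(\phi)}\,dx\in L^2(\mu_0)$. Following \cite{GRS75}, we call $\nu$ a \emph{Gibbs measure} if, for all discs $B\Subset B'$,
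\[
 \nu=e^{-V_B}\,\psi\,\mu_0\quad\text{on }\mathscr A(B'),
\]
where $\psi$ is measurable with respect to the Gaussian variables $\langle\phi,l\rangle$ with $l\in H^{-1}$ supported in $\overline{B'}\setminus B$. The following criterion is classical; compare \cite{AKR97}.

\begin{lem}\label{lem:gibbs}
Suppose that $\nu\ll\mu_0$ on every $\mathscr A(B)$, that all $\cD_hG$ are $\nu$-integrable, and that \eqref{eq:ibp} holds. Then $\nu$ is a Gibbs measure.
\end{lem}

\begin{proof}
Let $f$ be the density on $\mathscr A(B')$ and let $0\ne h\in C_c^\infty(B)$. Under $\mu_0$, the Gaussian variable $\tau=\langle\phi,Ah\rangle/\langle h,Ah\rangle$ is independent of $\phi'=\phi-\tau h$. Apply \eqref{eq:ibp} to products of a function of $\tau$ and a cylindrical function of $\phi'|_{B'}$. It follows that, for almost every $\phi'$, the function $\tau\mapsto f(\phi'+\tau h)$ is a weak solution of
\[
 \partial_\tau f=-\langle\Wick{P'(\phi)},h\rangle f=-(\partial_\tau V_B)f .
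\]
Hence $e^{V_B}f$ is almost surely unchanged by translations along $h$. Let $h$ run through an orthonormal basis of $H^1_0(B)$ contained in $C_c^\infty(B)$. Then $e^{V_B}f$ is measurable with respect to those variables $\langle\phi,l\rangle$ of $\mathscr A(B')$ which are orthogonal to all the $\langle\phi,Ah\rangle$. The covariance of these two variables is $\langle l,h\rangle$, so such an $l$ vanishes in $B$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We write $\Ent(\cdot\,|\,\cdot)$ for relative entropy. Test functions supported in the interior of $\Lambda_{L/2}$ are identified with their periodic extensions. The first lemma is the precise form of \eqref{eq:heur}.

\begin{lem}\label{lem:key}
Let $(\Phi_t)_{t\ge0}$ be a solution on $\T_L$ with $H\coloneqq\Ent(\Law(\Phi_0)\,|\,\mu_L)<\infty$. Let $h\ge0$, and suppose that $h$ and the test functions of $G\in\Cyl$ are supported in the interior of $\Lambda_{L/2}$. Then, for $T\ge3$,
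\[
 \big|\E[\cD_hG(\Phi_{2T})]\big|\le\|G\|_\infty\frac{\sqrt{2H}}{T}\,
 \Big\|\E\big[\langle\Phi_{2T},h\rangle\,\big|\,\cF_T\big]-\E\big[\langle\Phi_{2T},h\rangle\,\big|\,\cF_0\big]\Big\|_{L^2(\Omega)} .
\]
\end{lem}

The second lemma replaces a solution on the plane by a periodic one for a time almost proportional to the period.

\begin{lem}\label{lem:periodic}
Fix $\theta>0$, $h\in C_c^\infty(\R^2)$ and $G\in\Cyl$. There are $C$ and $L_0$ with the following property. For every solution $\Phi$ on the plane, every $s\ge5$ and every $L\ge L_0$, there is an adapted solution $(\Phi^L_t)_{t\ge s}$ on $\T_L$, driven by $W^L$, such that
\begin{equation}\label{eq:per-ent}
 \Ent\big(\Law(\Phi^L_{s+1})\,|\,\mu_L\big)\le CL^2 ,
\end{equation}
and such that, whenever $0\le t-s\le L(\log L)^{-\theta}$,
\begin{equation}\label{eq:per-close}
 \big\|\langle\Phi_t-\Phi_t^L,h\rangle\big\|_{L^2(\Omega)}+\big\|\cD_hG(\Phi_t)-\cD_hG(\Phi^L_t)\big\|_{L^2(\Omega)}\le L^{-1}.
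\end{equation}
\end{lem}

The third lemma provides compactness.

\begin{lem}\label{lem:local-ent}
For every disc $B$ there is $C_B<\infty$ such that, for all solutions on the plane and all $t\ge6$, the relative entropy of $\Law(\Phi_t)$ with respect to $\mu_0$ on $\mathscr A(B)$ is at most $C_B$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Every test function is a difference of two nonnegative ones, so we may assume $h\ge0$. By Lemma~\ref{lem:apriori}(1), it suffices to treat large $t$. Let $K$ be the largest integer with $2^{K+2}\le t$. For $0\le k\le K$ put
\[
 v_k=\Big\|\E\big[\langle\Phi_t,h\rangle\,\big|\,\cF_{t-2^k}\big]-\E\big[\langle\Phi_t,h\rangle\,\big|\,\cF_{t-2^{k+1}}\big]\Big\|_{L^2(\Omega)} .
\]
These martingale increments are orthogonal. Hence
\[
 \sum_{k=0}^Kv_k^2\le\E\big[\langle\Phi_t,h\rangle^2\big]\le C
\]
by Lemma~\ref{lem:apriori}(1), and there is $k\in[K/2,K]$ with $v_k^2\le 2C/K$. For this $k$ we set
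\[
 \theta=\tfrac12-\gamma,\qquad T=2^k,\qquad s=t-2T-1,\qquad L=4T(\log T)^\theta .
\]
For large $t$ we have $s\ge5$, $L\ge L_0$ and $t-s\le L(\log L)^{-\theta}$. Let $\Phi^L$ be given by Lemma~\ref{lem:periodic}.

We apply Lemma~\ref{lem:key} to $\Phi^L$ with the origin of time at $s+1=t-2T$. The difference of the two conditional expectations in that lemma is an orthogonal projection in $L^2(\Omega)$. By \eqref{eq:per-close}, the norm appearing there is therefore at most $v_k+L^{-1}$. Using \eqref{eq:per-ent} and \eqref{eq:per-close} again, we obtain
\[
 \big|\E[\cD_hG(\Phi_t)]\big|\le\frac1L+C\|G\|_\infty\frac LT\Big(v_k+\frac1L\Big)\lesssim K^{\theta-1/2}+2^{-K/2}.
\]
Since $K\asymp\log t$, this proves (1).

(2) Let $\nu_j$ be the law of $\Phi^j_{t_j}$. By Lemma~\ref{lem:apriori}(1), the $\nu_j$ are tight in a weighted Sobolev space of negative order. We pass to a subsequence with a weak limit $\nu$. By Lemma~\ref{lem:local-ent}, the densities of $\nu_j$ on $\mathscr A(B)$ are uniformly integrable in $L^1(\mu_0)$, hence weakly relatively compact. Testing against cylindrical functions shows that every weak limit point of these densities is the density of $\nu$. Thus $\nu\ll\mu_0$ on each $\mathscr A(B)$, and $\nu_j\to\nu$ locally.

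The function $\cD_hG$ is $\mathscr A(B)$-measurable for some $B$, and it is bounded in $L^2(\nu_j)$ uniformly in $j$. By truncation and (1),
\[
 \int\cD_hG\,d\nu=\lim_{j\to\infty}\int\cD_hG\,d\nu_j=0 .
\]
Lemma~\ref{lem:gibbs} shows that $\nu$ is a Gibbs measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first assertion follows from Theorem~\ref{thm:main}(2). If the law is periodic, then each $\Law(\Phi_t)$ is a limit point. It is therefore a Gibbs measure and, by the preceding proof, satisfies \eqref{eq:ibp}. It\^o's formula then gives $\frac d{dt}\E[G(\Phi_t)]=\E[\mathcal LG(\Phi_t)]=0$ for all $G\in\Cyl$.
\end{proof}

\section{Estimates on the linearized equation}\label{sec:lin}

In this section we prove Lemma~\ref{lem:key}.

\subsection{A lower bound on the Hessian}
The potential $\Wick{P''(\Phi)}$ in the linearized equation is not bounded below. The following form of Nelson's argument \cite{Sim74} shows that its negative part acts only like a power of a logarithm.

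\begin{lem}\label{lem:hessian}
Let $g\in H^1(\R^2)$ or $g\in H^1(\T_L)$, and let $\cN\ge2$. Suppose that $[\phi]_x\le\cN$ and $|y|_x\le\cN$ for all $x\in\operatorname{supp}g$. Then
\[
 \big\langle\Wick{P''(\phi+y)},g^2\big\rangle\ge-\frac12\|\nabla g\|^2-C(\log\cN)^n\|g\|^2 ,
\]
where $C$ depends only on $P$.
\end{lem}

\begin{proof}
By \eqref{eq:shift}, we have $\Wick{P''(\phi+y)}=(P'')_\delta(\phi_\delta+y)+R$, where
\[
 R=\sum_k\frac1{k!}P^{(k+2)}(y)\big(\Wick{\phi^k}-\Wick{\phi^k_\delta}\big).
\]
The polynomial $P''$ has even degree and a positive leading coefficient. By scaling, $(P'')_\delta\ge-C(1+c_\delta)^{(n-2)/2}$ on $\R$. By \eqref{eq:norms},
\[
 |\langle R,g^2\rangle|\le C\cN^n\delta^\kappa\|g^2\|_{W^{1,1}}\le C_1\cN^n\delta^\kappa\big(\|g\|^2+\|\nabla g\|^2\big).
\]
Choose the largest dyadic $\delta$ with $C_1\cN^n\delta^\kappa\le1/2$. Then $c_\delta\lesssim\log\cN$.
\end{proof}

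\subsection{The linearized flow on the torus}
In the rest of this section the torus and a finite time horizon are fixed, and constants may depend on both. We write $\mu=\mu_L$. Let $X$ be the solution with $X_0\sim\mu$. By (F2), it is stationary and its law is invariant under time reversal.

Let $\bar Z$ solve the linear equation with $\bar Z_0=X_0$. The law of $\bar Z$ has a square integrable density with respect to the law of $Z^L$. By (F1) and Lemma~\ref{lem:apriori}(2), the variable
\[
 \cN=2+\sup_{t,x}\big([\bar Z_t]_x+|X_t-\bar Z_t|_x\big)
\]
is moderate. Its tail is thus stretched exponential, and
\begin{equation}\label{eq:expmom}
 \E\big[\exp\big(q(\log\cN)^n\big)\big]<\infty\qquad\text{for every }q<\infty .
\end{equation}

Put $\cV_t=\Wick{P''(X_t)}$, which is a function of $X_t$. By \eqref{eq:norms} and Lemma~\ref{lem:hessian}, the symmetric forms of $A+\cV_t$ are bounded on $H^1$, and coercive after adding a constant. Hence
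\[
 \partial_tv=-\tfrac12(A+\cV_t)v
\]
has a propagator $J_{s,t}$ on $L^2(\T_L)$. It has the following properties.
\begin{itemize}
\item[(J1)] We have $\|J_{s,t}\|_{L^2\to L^2}\le\exp(C(\log\cN)^n)$, which has all moments by \eqref{eq:expmom}. This is the energy estimate.
\item[(J2)] If $h\ge0$, then $J_{s,t}h\ge0$. This follows by testing the equation against the negative part of $v$.
\item[(J3)] The adjoint $J_{0,u}^*$ is the propagator over $[0,u]$ for the potential $t\mapsto\cV_{u-t}$. This follows from the symmetry of the forms.
\end{itemize}
For a function $b$ of $\phi$ with values in $L^2(\T_L)$, define
\[
 \mathsf Q_tb(\phi)=\E\big[J_{0,t}^*\,b(X_t)\,\big|\,X_0=\phi\big].
\]
By (J1), $\mathsf Q_t$ preserves the class of $b$ having all moments under $\mu$. The Markov property gives $\mathsf Q_{t+u}=\mathsf Q_u\mathsf Q_t$. Representations of this kind go back to Helffer and Sj\"ostrand \cite{HS94}.

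\begin{lem}\label{lem:clark}
Let $F$ be a bounded smooth cylindrical function on $\T_L$, or $F=\langle\cdot,l\rangle$ with $l$ smooth. Then
\begin{equation}\label{eq:clark}
 \mathsf P_{t-s}F(X_s)=\mathsf P_tF(X_0)+\int_0^s\big\langle\mathsf Q_{t-u}DF(X_u),dW^L_u\big\rangle,\qquad0\le s\le t .
\end{equation}
If $F$ is bounded, then also
\begin{equation}\label{eq:ibpt}
 \int\mathsf P_tF\;\cD_hG\,d\mu=-\int G\,\langle\mathsf Q_tDF,h\rangle\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
Let $h(x)$ and $c(t,x)$ be smooth and deterministic. For $|\varepsilon|\le1$, let $X^\varepsilon$ be the solution with initial value $X_0+\varepsilon h$ and noise $W^L+\varepsilon\int_0^\cdot c_s\,ds$. This changes $\bar Z$ by a smooth deterministic function. By Lemma~\ref{lem:apriori}(2), $|X^\varepsilon_t-\bar Z_t|_x$ is bounded by a power of $\cN$, uniformly in $\varepsilon,t,x$. The quotient $v^\varepsilon=(X^\varepsilon-X)/\varepsilon$ solves
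\[
 \partial_tv^\varepsilon=-\tfrac12(A+\cV^\varepsilon)v^\varepsilon+c,\qquad v^\varepsilon_0=h,\qquad
 \cV^\varepsilon=\int_0^1\Wick{P''(X+\vartheta(X^\varepsilon-X))}\,d\vartheta .
\]
By Lemma~\ref{lem:hessian}, the norm of $v^\varepsilon$ in $L^\infty_tL^2\cap L^2_tH^1$ is at most $C\exp(C(\log\cN)^n)$. So $X^\varepsilon-X$ tends to zero in $L^\infty_tL^2$, and by interpolation in $L^\infty_tC^1$. Hence $\cV^\varepsilon\to\cV$ in $L^\infty_t\mathcal C^{-a}$. The energy estimate and dominated convergence give
\begin{equation}\label{eq:deriv}
 v^\varepsilon_t\longrightarrow J_{0,t}h+\int_0^tJ_{u,t}c_u\,du\qquad\text{in }L^p(\Omega;L^2),\quad p<\infty .
\end{equation}

Take $h=0$ and condition on $X_0$. By \eqref{eq:deriv} and the characterization of Sobolev spaces on Wiener space through directional derivatives \cite{Sug85}, $F(X_t)$ is Malliavin differentiable. Its derivative at time $u$ is $J_{u,t}^*DF(X_t)$. By the Markov property, the conditional expectation of this derivative given $\cF_u$ is $\mathsf Q_{t-u}DF(X_u)$. The Clark--Ocone formula gives \eqref{eq:clark}.

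Now take $c=0$. By \eqref{eq:deriv}, the derivative at $\varepsilon=0$ of
\[
 \int G(\phi)\,\mathsf P_tF(\phi+\varepsilon h)\,d\mu
\]
is $\int G\langle\mathsf Q_tDF,h\rangle\,d\mu$. Substituting $\phi\mapsto\phi-\varepsilon h$ and using the Cameron--Martin formula, we find that the same derivative equals $-\int\mathsf P_tF\,\cD_hG\,d\mu$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}
Let $f$ be the density of $\Law(\Phi_0)$ with respect to $\mu$, and put $F=\langle\cdot,h\rangle$. Let $v$ denote the $L^2(\Omega)$-norm in the statement. Then
\[
 \E[\cD_hG(\Phi_{2T})]=\int f\,\mathsf P_{2T}\cD_hG\,d\mu,\qquad
 v^2=\int f\,\big\{\mathsf P_T[(\mathsf P_TF)^2]-(\mathsf P_{2T}F)^2\big\}\,d\mu .
\]
The functions multiplying $f$ are bounded, by Lemma~\ref{lem:apriori}(1). Moreover, $f$ is an $L^1$-limit of smooth cylindrical densities, each bounded above and away from zero, whose entropies converge to $H$. We may therefore assume that $f$ itself is of this kind. Put
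\[
 f_s=\mathsf P_sf,\qquad \alpha_s=\mathsf Q_sDf,\qquad \omega_s=\mathsf Q_sh .
\]
By symmetry, $f_s$ is the density of $\Phi_s$.

\emph{Step 1: two energy bounds.} By \eqref{eq:clark}, $u\mapsto f_{T-u}(X_u)$ is a martingale with integrand $\alpha_{T-u}(X_u)$. It\^o's formula for $x\log x$ gives
\begin{equation}\label{eq:fisher}
 \frac12\int_0^T\!\!\int\frac{\|\alpha_s\|^2}{f_s}\,d\mu\,ds=\int f\log f\,d\mu-\int f_T\log f_T\,d\mu\le H .
\end{equation}
Next apply \eqref{eq:clark} to $F$ with $t=2T$, and use the It\^o isometry under the measure weighted by $f(X_0)$. This gives
\begin{equation}\label{eq:variance}
 \int_0^T\!\!\int\|\omega_{2T-s}\|^2f_s\,d\mu\,ds=v^2 .
\end{equation}

\emph{Step 2: positivity and time reversal.} By \eqref{eq:ibpt},
\begin{equation}\label{eq:step2}
 \big|\E[\cD_hG(\Phi_{2T})]\big|\le\|G\|_\infty\int|\langle\alpha_{2T},h\rangle|\,d\mu .
\end{equation}
Fix $s\in[0,T]$ and put $u=2T-s$. Since $\alpha_{2T}=\mathsf Q_u\alpha_s$, we have
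\[
 \langle\alpha_{2T}(X_0),h\rangle=\E\big[\langle\alpha_s(X_u),J_{0,u}h\rangle\,\big|\,X_0\big].
\]
Write $|\alpha_s|$ for the pointwise absolute value in the space variable. We use first (J2), and then (J3) together with the reversibility of $X$:
\[
 \int|\langle\alpha_{2T},h\rangle|\,d\mu
 \le\E\big\langle|\alpha_s|(X_u),J_{0,u}h\big\rangle
 =\E\big\langle|\alpha_s|(X_0),J_{0,u}^*h\big\rangle
 =\int\big\langle|\alpha_s|,\omega_{2T-s}\big\rangle\,d\mu .
\]

\emph{Step 3: conclusion.} The left-hand side does not depend on $s$. We integrate over $s\in[0,T]$ and apply the Cauchy--Schwarz inequality with weights $1/f_s$ and $f_s$. By \eqref{eq:fisher} and \eqref{eq:variance},
\[
 T\int|\langle\alpha_{2T},h\rangle|\,d\mu\le\sqrt{2H}\;v .
\]
Together with \eqref{eq:step2}, this proves the lemma. \qed

\section{Analysis of the periodic approximations}\label{sec:per}

In this section we prove Lemma~\ref{lem:periodic}. All moderate families below are also indexed by $\Phi$, $s$ and $L$.

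\subsection{Construction}
The difference $\zeta=Z-Z^L$ satisfies $(\partial_t+\frac12A)\zeta=0$ in the interior of $\Lambda_{L/2}$. By interior regularity and (F1), the variables
\[
 \sup_{u\in[t,t+1]}|\zeta_u|_x,\qquad x\in\Lambda_{L/2-4},
\]
are moderate.

Choose a cutoff $\eta$ which equals one on $\Lambda_{L/4}$, is supported in $\Lambda_{L/4+1}$, and has derivatives bounded uniformly in $L$. Let $y_0$ be the periodic extension of $\eta(Y_s+\zeta_s)$. We define $\Phi^L$ as the solution on $\T_L$ with
\[
 \Phi^L_s=Z^L_s+y_0 .
\]
Then $\Phi^L_s=\Phi_s$ on $\Lambda_{L/4}$.

The norms $|y_0|_x$ are moderate. The heat kernel of $A$ decays exponentially in space, uniformly in time, so the variables $\sup_{t\ge s}|e^{-(t-s)A/2}y_0|_x$ are moderate too. Apply Lemma~\ref{lem:apriori}(2) with $\bar Z_t=Z^L_t+e^{-(t-s)A/2}y_0$. For $Y^L=\Phi^L-Z^L$ we conclude that
\begin{equation}\label{eq:YL}
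 \sup_{u\in[t,t+1]}|Y^L_u|_x,\qquad t\ge s,\quad x\in\R^2,\qquad\text{is a moderate family.}
\end{equation}

\subsection{The entropy bound}
We have
\[
 Y^L_{s+1}=\int_s^{s+1}e^{-(s+1-u)A/2}b_u\,du,\qquad b_u=Y^L_u-\tfrac12(u-s)\Wick{P'(\Phi^L_u)},
\]
as one sees from the equation for $(u-s)Y^L_u$. By \eqref{eq:YL}, \eqref{eq:shift} and \eqref{eq:norms}, $\E\|b_u\|^2_{H^{-1/2}(\T_L)}\le CL^2$. Let $\nu=\Law(\Phi^L_{s+1})$. Lemma~\ref{lem:girsanov} gives $\Ent(\nu\,|\,\mu_{0,L})\le CL^2$. Now
\[
 \Ent(\nu\,|\,\mu_L)=\Ent(\nu\,|\,\mu_{0,L})+\int V_L\,d\nu+\log\mathcal Z_L .
\]
The middle term is at most $CL^2$ by \eqref{eq:YL}. Since $\Ent(\mu_L\,|\,\mu_{0,L})\ge0$, we have $\log\mathcal Z_L\le-\int V_L\,d\mu_L$. This is at most $CL^2$ by Lemma~\ref{lem:apriori}(1), applied to the stationary solution. Thus \eqref{eq:per-ent} holds.

\subsection{The speed of propagation}
In the interior of $\Lambda_{L/2}$, write $\Phi^L=Z+y$ with $y=Y^L-\zeta$, and put $D=\Phi-\Phi^L=Y-y$. There we have
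\[
 \partial_tD=-\tfrac12(A+\cV)D,\qquad\cV=\int_0^1\Wick{P''(Z+y+\vartheta D)}\,d\vartheta ,
\]
and $D_s=0$ on $\Lambda_{L/4}$.

Let $\cN=(\log L)^{M'}$. Let $E$ be the event that $[Z_u]_x$, $|Y_u|_x$ and $|y_u|_x$ are at most $\cN$ for all $x\in\Lambda_{L/4}$ and $u\in[s,s+L]$. This region is covered by $O(L^3)$ unit cubes. By \eqref{eq:tail}, we can fix $M'$ such that $\mathbb P(E^c)\le L^{-10}$ for large $L$.

Let $w(x)=\tilde\eta(x)\exp(-\sqrt{1+|x|^2})$, where the cutoff $\tilde\eta$ equals one on $\Lambda_{L/4-1}$, is supported in $\Lambda_{L/4}$, and has bounded gradient. Then
\[
 |\nabla w|^2\le2w^2+Ce^{-L/2}\mathbf 1_{\Lambda_{L/4}} .
\]
Testing the equation against $2w^2D$ gives
\[
 \frac d{dt}\|wD\|^2=-\|\nabla(wD)\|^2+\|D\nabla w\|^2-\|wD\|^2-\big\langle\cV,(wD)^2\big\rangle .
\]
On $E$, Lemma~\ref{lem:hessian} applies to each $y+\vartheta D$, which is a convex combination of $y$ and $Y$. Hence
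\[
 \frac d{dt}\|wD\|^2\le C(\log\log L)^n\|wD\|^2+CL^2\cN^2e^{-L/2}.
\]
If $t-s\le L(\log L)^{-\theta}$, then $(t-s)(\log\log L)^n=o(L)$. Gronwall's inequality gives $\|wD_t\|^2\le e^{-L/4}$ on $E$ for large $L$.

Let $B$ be a fixed disc containing the supports of $h$ and of the test functions of $G$. On $E$, the function $D_t$ is exponentially small in $L^2(B)$ and is $O(\cN)$ in $C^{3/2}(B)$. By interpolation it is exponentially small in $C^1(B)$. By \eqref{eq:shift}, both differences in \eqref{eq:per-close} are then $O(e^{-cL})$ on $E$. All the variables involved have bounded fourth moments, so the contribution of $E^c$ to the $L^2(\Omega)$-norms is $O(L^{-5/2})$. This proves \eqref{eq:per-close}. \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\subsection{Inequalities which do not involve the cutoff}
Consider a periodic box in $\varepsilon\Z^d$, $d\ge1$, with an even number of sites per side. On it, take the measure with density proportional to
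\begin{equation}\label{eq:lattice}
 \exp\Big\{-\varepsilon^d\sum_x\Big(\frac12\phi_x\big((1-\Delta_\varepsilon)\phi\big)_x+\frac\lambda4\phi_x^4+\frac{r+r_*}2\phi_x^2-b\phi_x\Big)\Big\}.
\end{equation}
Here $b\ge0$ is an external field, and the counterterm $r_*$ is any real number independent of $r$ and $b$. We denote expectations by $\langle\cdot\rangle$ and covariances by $\langle\cdot\,;\cdot\rangle$. Put $M(r,b)=\langle\phi_0\rangle$ and $\chi(r)=\partial_bM(r,0)$.

We use two classical results.
\begin{itemize}
\item[(F3)] \cite{ABF87} Consider an Ising model on a periodic box with weight $\exp(\mathcal H+\mathsf b\sum_i\sigma_i)$, where $\mathsf b>0$ and $\mathcal H=\sum_{\{i,j\}}J_{ij}\sigma_i\sigma_j$ has translation invariant couplings $J_{ij}\ge0$. Then $\mathsf M=\langle\sigma_0\rangle$ satisfies
\[
 \mathsf M\le\mathsf b\,\partial_{\mathsf b}\mathsf M+\mathsf M^3+\mathsf M^2\langle\sigma_0;\mathcal H\rangle .
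\]
\item[(F4)] \cite{SG73} Let $g>0$, $c=(3g)^{1/4}$ and $\phi=c^{-1}N^{-3/4}\sum_{i\le N}\sigma_i$. Under the weight $\exp(\frac12c^2\sqrt N\phi^2)$, the law of $\phi$ converges as $N\to\infty$ to the law with density proportional to $e^{-g\phi^4/4}$. The convergence extends to all correlation functions of finitely many such variables with an additional linear and quadratic interaction. In particular, \eqref{eq:lattice} satisfies the Griffiths and GHS inequalities.
\end{itemize}

\begin{lem}\label{lem:abf}
For $b>0$ we have
\begin{equation}\label{eq:abf}
 0\le-\partial_rM\le M\,\partial_bM,\qquad M\le b\,\partial_bM-3\lambda M^2\,\partial_rM .
\end{equation}
\end{lem}

\begin{proof}
We have $-\partial_rM=\frac12\varepsilon^d\sum_x\langle\phi_0;\phi_x^2\rangle$. The Griffiths and GHS inequalities give $0\le\langle\phi_0;\phi_x^2\rangle\le2M\langle\phi_0;\phi_x\rangle$. This proves the first claim.

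For the second, replace each $\phi_x$ by a block of $N$ Ising spins as in (F4), with $g=\varepsilon^d\lambda$. The pair interaction of the Ising system is, up to an additive constant,
\[
 \mathcal H=\frac{c^2\sqrt N}2\sum_x\phi_x^2+q(\phi).
\]
The quadratic form $q$ does not depend on $N$ and has nonnegative off-diagonal coefficients. For large $N$ all couplings are therefore nonnegative. If $N$ is a power of the number of sites per side, the system is translation invariant on a periodic box of higher dimension. So (F3) applies.

Let $M_N=\langle\phi_0\rangle$ in this system. Then $\mathsf M=cN^{-1/4}M_N$, and $\mathsf b$ is proportional to $b$. Dividing (F3) by $cN^{-1/4}$ gives
\[
 M_N\le b\,\partial_bM_N+c^2N^{-1/2}\big(M_N^3+M_N^2\langle\phi_0;q\rangle\big)+\frac{c^4}2M_N^2\sum_x\langle\phi_0;\phi_x^2\rangle .
\]
Let $N\to\infty$. The middle term vanishes, and $c^4=3\lambda\varepsilon^d$.
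\end{proof}

We now integrate these inequalities, as in \cite{ABF87}.

\begin{prop}\label{prop:lattice}
Fix $\lambda>0$. Consider any sequence of models \eqref{eq:lattice}, with arbitrary spacings, volumes and counterterms. If $\chi_j(r_0)\to\infty$, then for all $r<r_0$ and $b>0$,
\[
 \liminf_{j\to\infty}M_j(r,b)\ge\frac23\sqrt{\frac{r_0-r}\lambda}.
\]
\end{prop}

\begin{proof}
Combining the two parts of \eqref{eq:abf}, we get
\[
 \partial_b\Big(\frac bM\Big)=\frac{M-b\,\partial_bM}{M^2}\le3\lambda M\,\partial_bM .
\]
Hence $b/M\le1/\chi+\frac32\lambda M^2$. For each $\delta>0$ it follows that
\begin{equation}\label{eq:crit}
 \liminf_{j\to\infty}M_j(r_0,\delta)\ge\Big(\frac{2\delta}{3\lambda}\Big)^{1/3}.
\end{equation}

The second inequality in \eqref{eq:abf} can be written as
\[
 \frac1b\le\partial_b\log M-\frac{3\lambda}{2b}\,\partial_r(M^2).
\]
We integrate it over $[r,r_0]\times[\delta,b]$. Since $M$ decreases in $r$ and increases in $b$,
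\[
 (r_0-r)\log\frac b\delta\le(r_0-r)\log\frac{M_j(r,b)}{M_j(r_0,\delta)}+\frac{3\lambda}2M_j(r,b)^2\log\frac b\delta .
\]
Let $\bar M=\liminf_jM_j(r,b)$, which we may assume to be finite. Let $j\to\infty$ along a subsequence attaining $\bar M$, and use \eqref{eq:crit}. Then divide by $\log(1/\delta)$ and let $\delta\to0$. The result is
\[
 r_0-r\le\frac13(r_0-r)+\frac{3\lambda}2\bar M^2 ,
\]
which is the claim.
\end{proof}

\subsection{Construction of the invariant measures}
Let $d=2$ and $r<r_c$. Write $\mu_{L,b}$ for the measure on $\T_L$ with polynomial $P(x)-bx$, and $M_L(r,b)$ for its mean. Take for $r_*$ the Wick counterterm. For fixed $L$, the measures \eqref{eq:lattice} converge to $\mu_{L,b}$ as $\varepsilon\to0$, together with their moments \cite{GRS75,GRS76}.

Let $r<r_0<r_c$. Then $\sup_L\chi_L(r_0)=\infty$, while $\chi_L(r_0)\le CL^2$ by Lemma~\ref{lem:apriori}(1). So $\chi_{L_j}(r_0)\to\infty$ along some sequence $L_j\to\infty$. Fix $b>0$. We apply Proposition~\ref{prop:lattice} with spacings $\varepsilon_j$ so small that $\chi_j(r_0)$ and $M_j(r,b)$ are within $1/j$ of their continuum values. This gives
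\[
 \liminf_{j\to\infty}M_{L_j}(r,b)\ge\frac23\sqrt{\frac{r_0-r}\lambda}.
\]
Letting $r_0\uparrow r_c$ and $b\downarrow0$, a diagonal argument yields $L_i\to\infty$ and $b_i\to0$ with
\begin{equation}\label{eq:mag}
 \liminf_{i\to\infty}M_{L_i}(r,b_i)\ge\frac23\sqrt{\frac{r_c-r}\lambda}.
\end{equation}

Let $\Phi^i$ be the stationary solution on $\T_{L_i}$ with law $\mu_{L_i,b_i}$, driven by $W^{L_i}$ and started at time $-5$. In the interior of $\Lambda_{L_i/2}$ we write $\Phi^i=Z+y^i$, as in Section~\ref{sec:per}. Then $y^i$ solves \eqref{eq:Y} there, with the additional term $b_i/2$ on the right. By Lemma~\ref{lem:apriori}(1) and the Schauder estimates, $(y^i,\nabla y^i)$ is tight for locally uniform convergence on $(0,\infty)\times\R^2$.

Take a limit in law of $(W,(\Wick{Z^k})_{k\le n},y^i)$ along a subsequence, and call the last component $Y$. By \eqref{eq:shift}, $Y$ solves \eqref{eq:Y}. The increments of $W$ after time $t$ remain independent of the past of $(W,Y)$. Hence $\Phi=Z+Y$ is a solution on the plane.

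For every $t>0$, the law of $\Phi_t$ is the limit $\nu^+$ of the measures $\mu_{L_i,b_i}$. Thus $\nu^+$ is invariant for the dynamics and under translations. It is a Gibbs measure by Theorem~\ref{thm:main}. Second moments are uniformly bounded, so \eqref{eq:mag} gives the stated bound on the mean of $\nu^+$. Since $P$ is even, $-\Phi$ is a solution driven by $-W$, and its law is the required measure $\nu^-$. \qed

\appendix

\section{A priori estimates}\label{app:apriori}

Bounds which do not depend on initial or boundary values were proved for the quartic model in \cite{MoW20,BDW25}. For general $P$ we use a rescaling argument in the style of \cite{PQS07}. Let $Q_\rho=[-\rho^2,0]\times\overline{B(0,\rho)}$.

\begin{lem}\label{lem:blowup}
Let $\beta>0$. Suppose that $Y$ and $\nabla Y$ are continuous on $Q_2$ and that, in the interior of $Q_2$,
\[
 \Big(\partial_t-\frac12\Delta\Big)Y=-\beta Y^{n-1}+\sum_{k=0}^{n-2}X_kY^k .
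\]
Put $\mathfrak X=\max_k\sup_{-4\le t\le0}\|X_k(t)\|_0$. Then
\[
 \sup_{-1\le t\le0}\|Y_t\|_{C^{3/2}(B(0,1))}\le C(1+\mathfrak X)^M ,
\]
where $C$ and $M$ depend only on $n$ and $\beta$.
\end{lem}

\begin{proof}
Let $\sigma=2/(n-2)$, and note that $\sigma>a$. For $z=(t,x)\in Q_2$ put
\[
 m(z)=|Y(z)|^{1/\sigma}+|\nabla Y(z)|^{1/(\sigma+1)},\qquad d(z)=\min\big(\sqrt{t+4},\,2-|x|\big),
\]
and let $S=\max_{Q_2}d\,m$. We claim that $S\le C(1+\mathfrak X)^{1/(\sigma-a)}$. This bounds $Y$ and $\nabla Y$ on $Q_{3/2}$, and the lemma then follows from the interior Schauder estimates.

If the claim fails, there is a sequence of solutions with $S_j\ge j(1+\mathfrak X_j)^{1/(\sigma-a)}$. Let $z_j=(t_j,x_j)$ attain the maximum, and put $\ell_j=1/m(z_j)\le2/S_j$. Define
\[
 u_j(t,x)=\ell_j^\sigma\,Y^j(t_j+\ell_j^2t,\,x_j+\ell_jx),\qquad(t,x)\in Q_{S_j/2}.
\]
The corresponding points of $Q_2$ satisfy $d\ge d(z_j)/2$. Hence
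\[
 |u_j|^{1/\sigma}+|\nabla u_j|^{1/(\sigma+1)}\le2\quad\text{on }Q_{S_j/2},
\]
and this expression equals $1$ at the origin.

The function $u_j$ solves an equation of the same form, with the same $\beta$. Its coefficients are
\[
 \ell_j^{\sigma+2-\sigma k}X^j_k(t_j+\ell_j^2t,\,x_j+\ell_jx).
\]
Since $\sigma+2-\sigma k\ge\sigma$, their local $\mathcal C^{-a}$-norms are at most $\ell_j^{\sigma-a}\mathfrak X_j\le(2/j)^{\sigma-a}$. By the Schauder estimates, $u_j$ and $\nabla u_j$ are locally equicontinuous on $(-\infty,0]\times\R^2$. A subsequence converges, together with its gradient, to a bounded solution of
\[
 \partial_tu=\tfrac12\Delta u-\beta u^{n-1}\qquad\text{on }(-\infty,0]\times\R^2 .
\]
Comparison with the solutions of $\dot u=-\beta u^{n-1}$ gives $|u|\le((n-2)\beta T)^{-1/(n-2)}$ for every $T>0$. So $u=0$, which contradicts the normalization at the origin.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
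By \eqref{eq:shift}, equation \eqref{eq:Y} has the form required in Lemma~\ref{lem:blowup}. Each $X_k$ is a linear combination of $1$ and the Wick powers of $Z$, or of $Z^L$. Part (1) follows by applying that lemma to translates of $Q_2$ and using (F1) and \eqref{eq:shift}.

For (2), the difference $\Phi-\bar Z$ solves the same equation with $\bar Z$ in place of $Z$, and it vanishes at time $t_0$. By the Schauder estimates, it is continuous up to $t_0$ together with its gradient. Extend it, and the coefficients $X_k$, by zero to $t<t_0$. The equation then holds across $t_0$, and Lemma~\ref{lem:blowup} applies.
\end{proof}

\section{Stochastic estimates}\label{app:stoch}

The following bound uses the time-shifted Girsanov transform of \cite{MRS22}. It holds on $\R^2$, and on $\T_L$ with $Z^L$ and $\mu_{0,L}$ in place of $Z$ and $\mu_0$, with the same constant.

\begin{lem}\label{lem:girsanov}
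Let $b$ be adapted and put $U=\int_{t-1}^te^{-(t-u)A/2}b_u\,du$. Then
\[
 \Ent\big(\Law(Z_t+U)\,|\,\mu_0\big)\le C\sup_{t-1\le u\le t}\E\|b_u\|^2_{H^{-1/2}} .
\]
\end{lem}

\begin{proof}
For $u\in[t-\frac12,t]$ put $c_u=2e^{-(t-u)A/2}b_{2u-t}$. This process is adapted because $2u-t\le u$. A change of variables gives
\[
 U=\int_{t-1/2}^te^{-(t-u)A/2}c_u\,du .
\]
So $Z_t+U$ is obtained from $Z_{t-1/2}$ and the shifted noise $W+\int c$ by the same map that produces $Z_t$ from $Z_{t-1/2}$ and $W$. An adapted shift has relative entropy at most $\frac12\E\int\|c_u\|^2du$ \cite{Leh13}, and relative entropy decreases under maps. It remains to note that $\|c_u\|^2\lesssim(t-u)^{-1/2}\|b_{2u-t}\|^2_{H^{-1/2}}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local-ent}]
Let $\eta\in C_c^\infty(\R^2)$ equal one on $B$, and put $U_u=(u-t+1)\,\eta Y_u$ for $u\in[t-1,t]$. Then $U_{t-1}=0$, and $Z_t+U_t=\Phi_t$ on $B$. The source term
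\[
 b_u=\Big(\partial_u+\frac12A\Big)U_u=\eta Y_u-\frac{u-t+1}2\Big(\eta\Wick{P'(\Phi_u)}+2\nabla\eta\cdot\nabla Y_u+Y_u\Delta\eta\Big)
\]
has compact support. By Lemma~\ref{lem:apriori}(1) and \eqref{eq:norms}, $\E\|b_u\|^2_{H^{-1/2}}$ is bounded by a constant depending only on $B$ and $P$. Now apply Lemma~\ref{lem:girsanov}.
\end{proof}

\end{document}
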